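# The four-point connectivities of critical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove exact formulas for the scaling limits of the bulk four-point connection probabilities of critical site percolation on the triangular lattice. They are convergent sums, over isotopy classes of curves, of integrals of Virasoro conformal blocks against ratios of Gamma functions. More generally, we compute the four-point nesting function of CLE₆ in every topological sector. One combination of sectors is the four-point function of imaginary Liouville theory at central charge 0, which proves its crossing symmetry.

## 1. Introduction

### 1.1 Previous results

Consider critical site percolation on the triangular lattice of mesh δ. Let $P_2^\delta(z_1,z_2)$ and $P^\delta_{1234}$ be the probabilities that two, respectively four, points lie in one open cluster. Let $P^\delta_{12|34}$ be the probability that $z_1,z_2$ lie in one open cluster and $z_3,z_4$ in another.

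Camia [Ca] proved that these have Möbius covariant scaling limits. Covariance fixes the two- and three-point functions up to constants. Ang, Cai, Sun and Wu [ACSW1] computed the universal ratio of these constants, proving the Delfino–Viti conjecture, and posed the solution of the higher correlation functions as a main open problem.

For four points, the rigorous results I know concern short-distance asymptotics [CF], boundary points [B4], and the different model CLE₄ [Du].

In physics, the bulk four-point functions were studied by the numerical bootstrap [PRS, JS, HJS, NRJ]. Integral formulas for two-point functions in the disk were derived in [JSW, CJSW], using formal spectral decompositions. The recent letter [FCFT] presents formulas for sphere four-point functions of loop models and identifies $c\le1$ Liouville theory as a subsector. It thus anticipates the structure of Theorem 2, although I have not compared the formulas term by term. I know of no previous proof of any of the three results below.

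### 1.2 Notation

Put $\beta=\sqrt{2/3}$ and $Q=\beta+\beta^{-1}$. To $P\in\mathbb C$ attach
$$\Delta=P^2-\tfrac1{24},\qquad \theta=2\pi\beta P,\qquad w=2\cos\theta .$$
The value $P_0=1/\sqrt{24}$ has $\Delta=0$ and $w=1$. The value $P_*=\frac32P_0$ has $\Delta=\frac5{96}$ and $w=0$. Each point $z_i$ carries parameters $P_i,\Delta_i,w_i$, and we write $\sigma=\Delta_1+\Delta_2$. Derivatives and conformal radii at ∞ use the coordinate $1/x$.

A simple closed curve in $\Sigma=\hat{\mathbb C}\setminus\{z_1,\dots,z_4\}$ is trivial, *peripheral* (it cuts off one point), or *essential* (it splits the points into two pairs). Let $\mathcal S\cong\mathbb Q\cup\{\infty\}$ be the set of isotopy classes of essential curves.

Given $\gamma\in\mathcal S$, label the points so that γ separates $\{z_1,z_2\}$ from $\{z_3,z_4\}$. Let $m$ be the Möbius map sending them to $0,z,1,\infty$. Let
$$J(q)=16q\prod_{n\ge1}\Big(\frac{1+q^{2n}}{1+q^{2n-1}}\Big)^8$$
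be the modular covering $\mathbb D\setminus\{0\}\to\mathbb C\setminus\{0,1\}$. Take an arc from 0 to $z$ disjoint from γ and lift it by $J$, starting at 0. Its endpoint $q$ is the *nome* of γ, and it determines the pair $(z,\gamma)$. Set
$$\mathcal G_P^\gamma=\prod_i|m'(z_i)|^{2\Delta_i}\,F_\Delta(q)F_\Delta(\bar q).$$
Here $F_\Delta=z^{\Delta-\sigma}(1+O(z))$ is the $c=0$ Virasoro block, expanded in $q$ (Section 3). The two leading powers combine to $|16q|^{2\Delta-2\sigma}$.

All integrals below run from left to right along a sufficiently high horizontal line. By Lemma 2.2 and Proposition 3.1, they converge absolutely and do not depend on its height.

### 1.3 Results

For the first theorem take all $\Delta_i=5/96$ and $P=pP_0$, so that $\Delta=(p^2-1)/24$ and $\theta=\pi p/3$. Define
$$\mathsf r(p)=\prod_{\pm}\frac{\Gamma(\frac{3\pm p}4)\,\Gamma(\frac{1\pm p}3)}{\Gamma(\frac{1\pm p}4)\,\Gamma(\frac{2\pm p}3)},\qquad 
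[\phi]_\gamma=\frac{4\,\Gamma(1/3)}{9\,\Gamma(2/3)}\int\phi\;\mathsf r(p)\,16^{-2\Delta}\,\mathcal G^\gamma_P\,dp .$$

**Theorem 1.** For any four distinct points of $\mathbb C$ and any $s\in\mathcal S$,
$$\lim_{\delta\to0}\frac{P^\delta_{1234}}{P_2^\delta(0,1)^2}=[1]_s-\sum_{\gamma\in\mathcal S}\Big[\frac{e^{i\theta}}{\cos\theta}\Big]_\gamma ,$$
$$\lim_{\delta\to0}\frac{P^\delta_{12|34}}{P_2^\delta(0,1)^2}=\sum_{\gamma\text{ separating }\{z_1,z_2\}\text{ from }\{z_3,z_4\}}\Big[\frac{\sin^2\theta}{i\cos\theta\,\sin3\theta}\Big]_\gamma .$$
Both series converge and have nonnegative terms.

Now consider full-plane CLE₆. Its loops do not cross, so its essential loops form a *lamination* Λ: either ∅, or $k\geq 1$ copies $\gamma^k$ of one class. Let $\eta_i$ be the outermost loop peripheral to $z_i$, meaning the one farthest from $z_i$. Let $\mathrm{CR}(\eta,z)$ be the conformal radius at $z$ of the component of $\hat{\mathbb C}\setminus\eta$ containing $z$. For $P_i\in(0,P_*)$ set
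$$Z(\lambda)=\mathbb E\Big[\mathbf 1_{\Lambda=\lambda}\prod_{i=1}^4\mathrm{CR}(\eta_i,z_i)^{-2\Delta_i}\Big].$$

Let $\Gamma_\beta$ be the double Gamma function and $\Upsilon(x)=1/(\Gamma_\beta(x)\Gamma_\beta(Q-x))$. Put
$$\mathsf C(P_1,P_2,P_3)=c_0\prod_{\pm,\pm}\Upsilon\big(\tfrac Q2+P_1\pm P_2\pm P_3\big)\prod_{i=1}^3\frac{\Gamma_\beta(\beta+2P_i)\Gamma_\beta(\beta-2P_i)}{w_i},$$
with $c_0$ fixed by $\mathsf C(P_0,P_0,P_0)=1$. With the labelling adapted to γ, define
$$\rho(P)=\frac{w^2\sin(2\pi P/\beta)}{\sqrt2\,\sin\theta}\,\mathsf C(P_1,P_2,P)\,\mathsf C(P,P_3,P_4),\qquad \langle\phi\rangle_\gamma=\int\phi\,\rho\,\mathcal G_P^\gamma\,dP .$$

**Theorem 2.** Let $\phi_k=-2i\sin\theta\cdot w^{-k-1}$. For all $\gamma,s\in\mathcal S$ and $k\ge1$,
$$Z(\gamma^k)=\langle\phi_k\rangle_\gamma, \tag{1.1}$$
$$Z(\varnothing)+\sum_{\gamma\in\mathcal S}\sum_{j\ge1}\binom{2j}{j}Z(\gamma^{2j})=\langle1\rangle_s. \tag{1.2}$$

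By the shift equations of $\Gamma_\beta$, the density ρ equals
$$\rho_0(P)=\frac{\prod_{\pm,\pm}\Upsilon(\frac Q2+P\pm P_1\pm P_2)\,\Upsilon(\frac Q2+P\pm P_3\pm P_4)}{\Upsilon(\beta+2P)\,\Upsilon(\beta-2P)} \tag{1.3}$$
times a symmetric function of $P_1,\dots,P_4$. This is the spectral density of the $c\le1$ Liouville theory of Ribault and Santachiara [RS], who tested its crossing symmetry numerically.

**Corollary 3.** At $c=0$ the four-point function $\int\rho_0\,\mathcal G^s_P\,dP$ does not depend on $s\in\mathcal S$, for all $P_1,\dots,P_4\in\mathbb C$.

As a consistency check, the poles $p=\pm3/2$ of the $s$-term in $P_{1234}$ have total coefficient $2\cdot16^{-5/48}\,\mathsf r(3/2)/\mathsf r(1)\approx1.0445$. This is the square of the Delfino–Viti constant $1.0220$.

### 1.4 Method

The proof has three parts.

1. We prove that the blocks converge for every nome once $\operatorname{Im}P$ is large, with bounds uniform in $P$. A positive radius of convergence for generic parameters was known [LF].

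2. We prove (1.1) for $k\ge4$ by cutting along a loop. The integration by parts comes from [CP, BJ, GQW], and the cutting strategy appears formally in [JSW]. We replace the formal spectral resolution by a moment problem. Its triangular inversion is related to the block duality in [CJSW].

3. Cutting cannot reach the event that all four points are connected, since then there is no separating loop. We construct a discrete holomorphic observable by evaluating the disorder configurations of Khristoforov and Smirnov [KS] with the Kauffman bracket. Its monodromy realizes Verlinde's loop operator [Ve] and removes the essential loops one at a time.

The third part is specific to percolation. I make no claim for other values of κ.

## 2. Inputs

We use the following known results.

**(I1)** Percolation interfaces converge to CLE₆ [CN]. With Dobrushin boundary conditions they converge to chordal SLE₆ with independent CLE₆'s in the complementary components. Full-plane CLE₆ is Möbius invariant [GMQ] and has two further properties.

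- *Markov property.* Given a loop and everything outside one of its complementary components, the loops in that component form a CLE₆.
- *Locality.* A conformal map $\Omega\to\Omega'$ of Jordan domains sends the loops contained in Ω to a family with the law of the loops contained in Ω′.

**(I2)** [SSW] For the outermost CLE₆ loop around 0 in $\mathbb D$, we have $\mathbb E[\mathrm{CR}^{-2\Delta}]=1/w$ when $\operatorname{Re}\Delta<5/96$. In particular $\mu:=\mathbb E[-\log \mathrm{CR}]=2\sqrt3\,\pi$.

**(I3)** [ACSW1, Theorem 8.3] For three points $0,1,\infty$ and $\operatorname{Re}\Delta_i<5/96$,
$$\mathbb E\prod_{i=1}^3\mathrm{CR}(\eta_i,z_i)^{-2\Delta_i}=\mathsf C(P_1,P_2,P_3).$$
This is their formula at $\gamma=2\beta$, $\alpha_i=Q-2P_i$, simplified by the shift equations.

**(I4)** Consider the intensity measure of loops ℓ separating 0 from ∞. Write the component of 0 as $rf(\mathbb D)$, with $f(0)=0$ and $f'(0)=1$, and write $\mathrm{CR}(\ell,\infty)=e^{-\vartheta}/r$. By scale invariance and (I2), this measure is $\frac{dr}{\mu r}\otimes\mathbb P^\#$, where $\mathbb P^\#$ is a probability law for $(f,\vartheta)$. We have $\vartheta\ge0$, and by [ACSW2, Theorems 1.1 and 1.3],
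$$T(\Delta):=\mathbb E^\#[e^{2\Delta\vartheta}]=\frac{4P/\beta}{\sin(2\pi P/\beta)}\qquad(\operatorname{Re}\Delta<1/8).$$

**(I5)** We use RSW and FKG, and the following estimates, uniform in δ.

- A monochromatic arm crosses an annulus of ratio ε with probability at most $\varepsilon^{5/48-o(1)}$. In the scaling limit the bound is $C\varepsilon^{5/48}$ [LSW].
- By FKG, an interface therefore crosses it with probability at most $C\varepsilon^{1/5}$.
- The maximal number of disjoint interface arcs of diameter at least $r$ in a bounded region has exponential moments of all orders [Ai].

Fix small disjoint disks $B_i\ni z_i$. Let $W_i=\mathrm{CR}^{-2\Delta_i}$, computed for the outermost loop around $z_i$ that is contained in $B_i$. On the lattice, replace CR by δ if it is smaller or if there is no such loop. The $W_i$ are independent. Let $m_i$ count the loops peripheral to $z_i$ that are not contained in $B_i$.

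**Lemma 2.1.**

(a) $\prod W_i$ is bounded in $L^{1+c}$ for some $c>0$, uniformly in δ.

(b) Given the $\eta_i$ and everything outside them, $\prod w_i^{m_i}W_i$ has mean $\prod\mathrm{CR}(\eta_i,z_i)^{-2\Delta_i}$.

(c) With $|\lambda|$ the number of curves in λ, we have $\sum_\lambda3^{|\lambda|}Z(\lambda)\le C\prod(1+\mathbb EW_i)$. Each $Z(\lambda)$ is continuous in the points.

*Proof.* If the conformal radius defining $W_i$ is below ε, a monochromatic arm joins $B(z_i,\varepsilon)$ to $\partial B_i$. Since $2\Delta_i<5/48$, this gives (a).

Number the loops peripheral to $z_i$ inward by $m=0,1,\dots$. By (I2), $w_i^m\mathrm{CR}^{-2\Delta_i}$ is a martingale. Up to time $m_i$ it is dominated by the integrable variable $2^{m_i}(C+W_i)$. Optional stopping gives (b).

Finally, $\mathrm{CR}(\eta_i,z_i)^{-2\Delta_i}\le C+W_i$, and $|\Lambda|$ is bounded by a count of macroscopic arcs outside the $B_i$. This gives the bound in (c). The integrand of $Z(\lambda)$ is almost surely continuous at given points, and it is uniformly integrable by (a). ∎

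**Lemma 2.2.** For $\operatorname{Im}P$ large, locally uniformly in $P_i\in\mathbb C$,
$$|16^{2\Delta}\rho_0(P)|\le C|P|^C\exp\big(C|P|e^{-c\operatorname{Im}P}\big).$$

*Proof.* For $\operatorname{Im}x\ge2$,
$$\log\Upsilon(\tfrac Q2+x)=x^2\log(-ix)-\tfrac32x^2+O\big(\log|x|+|x|e^{-2\pi\beta\operatorname{Im}x}\big).$$
Indeed, by symmetry assume $\operatorname{Re}x\ge0$, and write $\Upsilon=S_\beta/\Gamma_\beta^2$ with $S_\beta$ the double sine function. Apply Stirling's formula to $\Gamma_\beta$. Move the argument of $S_\beta$ into a fixed vertical strip using $S_\beta(u+\beta)=2\sin(\pi\beta u)S_\beta(u)$.

Inserted in (1.3), the main terms sum to $-P^2\log256+O(\log|P|)$. ∎

## 3. Conformal blocks

Let $V_\Delta$ be the Verma module for $[L_m,L_n]=(m-n)L_{m+n}$, with highest vector $e$ and Shapovalov form $(\cdot,\cdot)$. It is irreducible for $\operatorname{Im}P>0$ [KR].

For a vector field $\xi=\sum\xi_nx^{n+1}\partial_x$, put $L(\xi)=\sum\xi_nL_n$. The $L_n$ with $n\ge0$ integrate to a representation $R$ of formal coordinate changes fixing 0. It satisfies $R(f)L(\xi)R(f)^{-1}=L(f_*\xi)$.

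The three-point functional $\mathsf b_{34}$ on $V_\Delta$ is determined by $\mathsf b_{34}(e)=1$ and
$$\mathsf b_{34}(L(\xi)v)=-\big(\Delta_3\xi'(1)+\Delta_4\xi'(\infty)\big)\mathsf b_{34}(v). \tag{3.1}$$
Here ξ ranges over the rational vector fields that vanish at $1,\infty$ and have no pole except at 0. These are spanned by $(x^{1-n}-x)\partial_x$, $n\ge1$.

Let $\chi_j$ be the level-$j$ vector representing $\mathsf b_{21}$ at that level, and put $\chi(z)=\sum_jz^{\Delta-\sigma+j}\chi_j$. Transposing (3.1) and integrating gives
$$R(f)\chi(z)=f'(0)^{\Delta_1}f'(z)^{\Delta_2}\chi(f(z)). \tag{3.2}$$
The block is the formal series $F_\Delta(q)=\mathsf b_{34}(\chi(J(q)))$.

**Proposition 3.1.** For each $r<1$ there are $y_r$ and $C_r$ with the following property. For $\operatorname{Im}P\ge y_r$, the power series $16^{-\Delta}q^{\sigma-\Delta}F_\Delta(q)$ converges on $|q|\le r$ and is bounded there by $C_r$. The constants are locally uniform in $\Delta_i\in\mathbb C$.

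*Proof.* **Step 1: the pillow representation.** Let $k(\zeta)=4\zeta/(1+\zeta)^2$. Let $\psi=\sum\psi_d$ and $\psi'=\sum\psi_d'$ be the formal vectors, graded by level, that represent $4^{-\Delta}\mathsf b_{34}R(k)$ and $4^{-\Delta}\mathsf b_{21}R(k)$. Then $\psi_0=\psi_0'=e$ and
$$F_\Delta(q)=16^\Delta q^{\Delta-\sigma}N(q)\sum_dq^d(\psi_d,\psi'_d), \tag{3.3}$$
where $N$ is holomorphic in $\mathbb D$ and independent of Δ [MSZ, §7].

Formula (3.3) is an instance of the formal sewing identity [Hu]. Sew two spheres by $\zeta\zeta'=q$, in the coordinates $x=k(\zeta)$ and $x'=k(\zeta')$. The sewn series is the block at the cross-ratio of the resulting sphere, times the $\Delta_i$-th powers of the derivatives of the uniformizing map at the marked points.

For $k=\mathrm{id}$ this is the definition of the block. If $k$ and $q$ vary with the cross-ratio fixed, the gluing map varies by a difference of two vector fields, holomorphic on the two sides and vanishing at the marked points. By (3.1), both expressions then have the same logarithmic derivative, order by order in $q$. For our $k$, the sewn sphere is $\mathbb C^*/(\zeta\sim\zeta^{-1}\sim q^2\zeta)$, marked at $\pm1,\pm q$. It exists for all $0<|q|<1$ and has cross-ratio $J(q)$.

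The field $(\zeta^{1-n}-\zeta^{1+n})\partial_\zeta$ descends under $k$ to a field with $\xi'(1)=-4n$ and $\xi'(\infty)=-4n(-1)^n$. So (3.1) gives
$$(L_n-L_{-n})\psi=c_n\psi,\qquad c_n=4n(\Delta_3+(-1)^n\Delta_4). \tag{3.4}$$
The analogous relation holds for ψ′.

**Step 2: Fock space.** Take oscillators with $[a_m,a_n]=m\delta_{m+n,0}$, $a_n^*=a_{-n}$ and $a_0=0$, acting on their Fock space with its Hilbert norm. For $n\neq0$ put $\ell_n=\frac12\sum_ja_ja_{n-j}$.

For either sign of $\nu=\pm1/\sqrt{12}$, the operators $L_n=\ell_n+(\sqrt2P+\nu n)a_n$ realize $V_\Delta$ [KR]. The Shapovalov form is the bilinear Fock pairing between the two realizations. Hence $|(\psi_d,\psi_d')|\le\|\psi_d\|\|\psi_d'\|$, and it suffices to bound $\sum_d r^{2d}\|\psi_d\|^2$ for every $r<1$.

Put $b_{n,d}=a_n\psi_d-a_{-n}\psi_{d-2n}$, with $\psi_d=0$ for $d<0$. Then (3.4) reads
$$\ell_n\psi_d-\ell_{-n}\psi_{d-2n}+(\sqrt2P+\nu n)b_{n,d}+2\nu n\,a_{-n}\psi_{d-2n}=c_n\psi_{d-n}.$$
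Fix $D$. Take the inner product with $nb_{n,d}$, sum over $n\ge1$ and $d\in\{D,D-2n,D-4n,\dots\}$, and take imaginary parts.

The terms containing $\ell_{\pm n}$ almost cancel. Since $[a_n,\ell_{-n}]=0$, the diagonal terms at levels below $D$ occur in complex conjugate pairs. The diagonal term at level $D$ is real, because
$$\sum_{n\ge1}na_{-n}\ell_n=\tfrac12\sum_{i,j\ge1}(i+j)\,(a_{-i-j}a_ia_j+a_{-i}a_{-j}a_{i+j})$$
is symmetric. The two cross terms between levels $d$ and $d-2n$ are conjugate up to the commutator $[\ell_{-n},a_{-n}]=na_{-2n}$.

Bounding the remaining terms by the AM–GM inequality, we obtain
$$(\sqrt2\operatorname{Im}P-1)\sum_{n,d} n\|b_{n,d}\|^2\le\sum_{n,d}\Big(n^2\|a_{2n}\psi_d\|\|\psi_{d-2n}\|+Cn^3\|a_{-n}\psi_{d-2n}\|^2+Cn^3\|\psi_{d-n}\|^2\Big). \tag{3.5}$$

**Step 3: summation.** Fix a cutoff $M$ and let $0<t\le r$. Constants may now depend on $r$, but not on $M$, $t$ or $P$. With sums over $d\le M$, set
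$$S=\sum_d t^{2d}\|\psi_d\|^2,\quad u_n^2=\sum_d t^{2d}\|a_n\psi_d\|^2,\quad v_n^2=\sum_d t^{2d}\|b_{n,d}\|^2,\quad E=\sum_nnu_n^2 .$$
Keep only $d=D$ on the left of (3.5), multiply by $t^{2D}$, and sum over $D\le M$. Using $\|a_{-n}v\|^2=\|a_nv\|^2+n\|v\|^2$, we get
$$(\sqrt2\operatorname{Im}P-1)\sum_n nv_n^2\le C\sum_n\Big(n^2t^{2n}u_{2n}\sqrt S+n^3t^{4n}(u_n^2+nS)+n^3t^{2n}S\Big)\le C(E+t^2S).$$

The definition of $b_{n,d}$ gives $u_n\le v_n+t^{2n}(u_n+\sqrt{nS})$. Hence $E\le C(\sum nv_n^2+t^2S)$. For $\operatorname{Im}P$ large, these two inequalities give $E\le Ct^2S$.

The level operator is $\sum a_{-n}a_n$, so $tS'(t)=2\sum u_n^2\le Ct^2S$. Since $S(0)=1$, we conclude that $S(r)\le e^C$, uniformly in $M$ and $P$. ∎

## 4. Four or more essential loops

Place the points at $0,z,1,\infty$. For a simply connected domain $D\ni0$, let $f_D:\mathbb D\to D$ be the Riemann map with $f_D(0)=0$ and $r_D=f_D'(0)>0$. We use two measures on such domains.

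- Take the third loop separating 0 from $\{1,\infty\}$, counted from the side of $\{1,\infty\}$. Let $\mathbf M$ be the law of its component containing 0, weighted by $\mathrm{CR}(\eta_3,1)^{-2\Delta_3}\mathrm{CR}(\eta_4,\infty)^{-2\Delta_4}$. Here $\eta_3,\eta_4$ refer to the triple $0,1,\infty$.
- Let $\mathbf N_h$ be the measure in (I4), weighted by $\mathrm{CR}(\ell,\infty)^{-2h}$.

By (I2) and (I3),
$$\mathsf A(\Delta):=\mathbf M[r_D^{-2\Delta}]=w^{-2}\,\mathsf C(P,P_3,P_4).$$

For real $\Delta<-1$, let $\langle\cdot,\cdot\rangle$ be the Hermitian Shapovalov form, linear in the first argument. Put
$$G_{v,v'}(D)=\langle R(f_D^{-1})v,R(f_D^{-1})v'\rangle .$$

**Lemma 4.1 (Ward identities).**

(a) If $v,v'$ have levels at most $j,j'$ and $2\Delta+j+j'<0$, then $\mathbf M[G_{v,v'}]=\mathsf A(\Delta)\,\mathsf b_{34}(v)\overline{\mathsf b_{34}(v')}$.

(b) If $v,v'$ both have level $j\ge1$ and $h=\Delta+j<0$, then $\mathbb E^\#[e^{2h\vartheta}G_{v,v'}]=0$.

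*Proof.* Let ξ be a complex multiple of $(x^{1-n}-x)\partial_x$ in case (a), and of $x^{1-n}\partial_x$ in case (b), with $n\geq1$. Move $\hat{\mathbb C}\setminus D$ by the flow of ξ, and write $\partial_\xi$ for the derivative at time 0.

Schiffer's variational formula (see [CP, BJ]) states that
$$(\partial_\xi f_D^{-1})\circ f_D=\upsilon-(f_D^{-1})_*\xi,$$
where υ is a Laurent polynomial vector field tangent to the unit circle. The remainder is uniform for $r_D$ in a compact subset of $(0,\infty)$. Thus $\partial_\xi R(f_D^{-1})=L(\upsilon)R(f_D^{-1})-R(f_D^{-1})L(\xi)$. Tangency makes $L(\upsilon)$ skew-adjoint, so
$$\partial_\xi G_{v,v'}=-G_{L(\xi)v,v'}-G_{v,L(\xi)v'}. \tag{4.1}$$

The selected loop and its weight are determined by the loops in $\hat{\mathbb C}\setminus D$. Let $H=\kappa(\log r_D)G_{v,v'}$ with $\kappa\in C_c^\infty(\mathbb R)$. Locality and the covariance of conformal radii give
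$$\mathbf M[\partial_\xi H]=2\operatorname{Re}\big(\Delta_3\xi'(1)+\Delta_4\xi'(\infty)\big)\mathbf M[H],\qquad \mathbf N_h[\partial_\xi H]=0 .$$
Apply this with $v$ of level $j-n$ and $v'$ of level $j'$. By Koebe's estimates, $G_{v,v'}=O(r_D^{n-2\Delta-j-j'})$ and $\partial_\xi\log r_D=O(r_D^{-n})$.

In case (a), $\mathbf M$ is finite and $r_D\le4$. So the term containing κ′ disappears as $\kappa\to1$. Comparing ξ with $i\xi$ separates the two terms of (4.1). Hence $v\mapsto\mathbf M[G_{v,v'}]$ satisfies (3.1), and the conjugate relation holds in $v'$. Induction on the levels proves (a).

In case (b), the two bounds above are exact homogeneities under scaling. The κ′ term is therefore a multiple of $\int\kappa'=0$. Separating the terms as before gives $\mathbb E^\#[e^{2h\vartheta}G_{L_{-n}v,v'}]=0$. ∎

**Proposition 4.2.** Formula (1.1) holds for $k\ge4$.

*Proof.* **Step 1: cutting.** Let $n=k-3\ge1$. For CLE₆ in $\mathbb D$, define the radial function
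$$U(u)=\mathbb E\big[\mathrm{CR}(\eta_1,0)^{-2\Delta_1}\mathrm{CR}(\eta_2,u)^{-2\Delta_2};\ \text{exactly $n$ loops surround both $0$ and $u$}\big].$$
For $g$ univalent on $\mathbb D$ with $g(0)=0$ and $g'(0)>0$, set
$$U^g(g(u))=g'(0)^{-2\Delta_1}|g'(u)|^{-2\Delta_2}U(u),$$
and set $U^g=0$ outside $g(\mathbb D)$.

Under $\mathbf M$, the map $f_D$ omits $1,\infty$ and vanishes only at 0. So $f_D=J\circ g_D$ with $g_D:\mathbb D\to\mathbb D$ univalent.

Suppose $\Lambda=\gamma^k$. The fourth essential loop lies in $\bar D$ and surrounds $z$, so $z=f_D(u)$ for some $u$. The nome of γ is then $g_D(u)$, and exactly $n$ loops in $D$ surround both points. The converse also holds. The Markov property gives
$$\tilde Z(q):=16^{2\Delta_1}|J'(q)|^{2\Delta_2}Z(\gamma^k)=\mathbf M[U^{g_D}(q)]. \tag{4.2}$$

For $h-h'\in\mathbb Z$ define
$$\mathcal M_{h,h'}[U]=\int U(x)\,x^{\sigma-h-1}\bar x^{\sigma-h'-1}d^2x,\qquad \hat U(\Delta)=\frac{\mathbb E^\#\big[e^{2\Delta\vartheta}\mathcal M_{\Delta,\Delta}[U^f]\big]}{T(\Delta)} .$$
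The integral $\mathbf N_\Delta[U^{f_D}(1)]$ selects the $(n+1)$-st loop separating $\{0,1\}$ from ∞. By (I2) and (I3) it equals $w^{-n}\mathsf C(P_1,P_2,P)$. Writing it out with (I4) and rotation invariance gives
$$\hat U(\Delta)=2\pi\mu\,w^{-n}\,\mathsf C(P_1,P_2,P)/T(\Delta). \tag{4.3}$$

**Step 2: a triangular system.** Define coefficients $t_i$ and $\mathsf f_j$ by
$$g'(0)^{-\Delta_1}g'(u)^{1-\Delta_2}g(u)^{\sigma-h-1}=\sum_{i\ge0}t_i(h,g)\,u^{\sigma-h-1+i},$$
$$\tilde F_\Delta(q):=16^{\Delta_1}J'(q)^{\Delta_2}F_\Delta(q)=\sum_{j\ge0}\mathsf f_j(\Delta)\,q^{\Delta-\sigma+j}.$$
By (3.2) and Lagrange inversion,
$$R(g^{-1})\chi_j=\sum_{m\le j}t_{j-m}(\Delta+j,g)\,\chi_m,\qquad \mathsf f_j=\mathsf b_{34}(R(J)\chi_j).$$

Fix real $h,h'<-1$ with $h-h'\in\mathbb Z$, and let Δ range over $\min(h,h')-\mathbb N$. Put $\mathsf n_m(\Delta)=\langle\chi_m,\chi_m\rangle$ and
$$\mathsf x(\Delta)=\mathbf M\big[t_{h-\Delta}(h,g_D)\overline{t_{h'-\Delta}(h',g_D)}\big],\qquad \mathsf y(\Delta)=\mathsf A(\Delta)\,\mathsf f_{h-\Delta}(\Delta)\,\mathsf f_{h'-\Delta}(\Delta),$$
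$$\mathsf d_i(\Delta)=\mathbb E^\#\big[e^{2\Delta\vartheta}|t_i(\Delta,f)|^2\big]/T(\Delta)\ \ge0 .$$

Apply Lemma 4.1(a) to $R(J)\chi_{h-\Delta}$ and $R(J)\chi_{h'-\Delta}$, and Lemma 4.1(b) to $v=v'=\chi_j$. This gives the finite identities
$$\sum_m\mathsf n_m(\Delta)\,\mathsf x(\Delta+m)=\mathsf y(\Delta),\qquad\sum_{m\le j}\mathsf n_m(\Delta)\,\mathsf d_{j-m}(\Delta+j)=\delta_{j0}.$$
The second identity inverts the first:
$$\mathsf x(\Delta)=\sum_i\mathsf d_i(\Delta+i)\,\mathsf y(\Delta+i). \tag{4.4}$$

**Step 3: moments.** Fix $r<r'<1$. Put $U_r=U\mathbf 1_{|u|\le r}$ and $\tilde Z_r=\mathbf M[U_r^{g_D}]$. By the Schwarz lemma, $\tilde Z_r$ is supported in $|q|\le r$.

On the line $\operatorname{Re}\Delta=-b$, with $b\ge b_0$ large and $\operatorname{Im}P>0$, we have four bounds.

- $|\mathsf C(P,P_3,P_4)|\le C4^{2b}$, by (I3) and Koebe's theorem.
- $|T\hat U_r|\le C(4r)^{2b}$, because $e^{-\vartheta}|f(u)|\le4|u|$ by Koebe's theorem and the Schwarz lemma.
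- $|w^{-2}/T|\le Ce^{-c|P|}$, because $2\beta>1/\beta$ and $\operatorname{Im}P\ge|P|/\sqrt2$. This is why we cut along the third loop.
- $|\mathsf f_j|\le C16^{-b}r'^{-j}$, by Proposition 3.1.

Together they give
$$|\mathsf A\,\hat U_r\,\mathsf f_j\,\mathsf f_{j'}|\le C\,r^{2b}\,r'^{-j-j'}e^{-c|P|}. \tag{4.5}$$

A change of variables and angular integration show that
$$\mathcal M_{h,h'}[\tilde Z_r]=\sum_\Delta\mathsf x(\Delta)\,\mathcal M_{\Delta,\Delta}[U_r],\qquad \hat U_r(\Delta)=\sum_i\mathsf d_i(\Delta)\,\mathcal M_{\Delta-i,\Delta-i}[U_r].$$
Koebe's distortion theorem justifies the termwise integration. Now insert (4.4). Since $\mathsf d_i\ge0$, the bound (4.5) makes the double sum absolutely convergent. Therefore
$$\mathcal M_{h,h'}[\tilde Z_r]=\sum_\Delta\mathsf y(\Delta)\,\hat U_r(\Delta). \tag{4.6}$$

**Step 4: inversion.** Put
$$I_{jj'}(q)=\frac{q^j\bar q^{j'}}{2\pi^2i}\int_{\operatorname{Re}\Delta=-b}\mathsf A\,\hat U_r\,\mathsf f_j\,\mathsf f_{j'}\,|q|^{2\Delta-2\sigma}\,d\Delta .$$
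By (4.5), this is independent of $b\ge b_0$, vanishes for $|q|>r$, and is absolutely summable over $j,j'$.

Let $h,h'<-b_0$. By Mellin inversion, $\mathcal M_{h,h'}[I_{jj'}]$ equals $\mathsf y(\Delta)\hat U_r(\Delta)$ if $h-j=h'-j'=\Delta$, and it vanishes if $h-j\neq h'-j'$. So $\sum I_{jj'}$ has the moments (4.6). By Stone–Weierstrass, it equals $\tilde Z_r$ almost everywhere.

For $q$ in a compact set, sum under the integral and move the contour to a line independent of $r$. Dominated convergence as $r\uparrow1$ gives
$$\tilde Z(q)=\frac1{2\pi^2i}\int\mathsf A\,\hat U\,\tilde F_\Delta(q)\tilde F_\Delta(\bar q)\,d\Delta .$$
By continuity this holds for every $q\neq0$. Insert (4.3) and use $d\Delta=2P\,dP$ and $\mu\beta/2\pi=\sqrt2$. We obtain
$$Z(\gamma^k)=-i\sqrt2\int\sin(2\pi P/\beta)\,\mathsf C(P_1,P_2,P)\,\mathsf C(P,P_3,P_4)\,w^{1-k}\,\mathcal G_P^\gamma\,dP .$$
The integrand is $\phi_k\rho\,\mathcal G^\gamma_P$. The contour is a hyperbola in the $P$-plane. Lemma 2.2 and the decay of $|q|^{2P^2}\phi_k$ allow us to flatten it to a horizontal line. ∎

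## 5. A holomorphic observable from the Kauffman bracket

Let $A=e^{-i\pi/3}$. Given a link in $\Sigma\times\mathbb R$, resolve each crossing by Kauffman's rule, with coefficients $A$ and $A^{-1}$. Replace each trivial circle by $-A^2-A^{-2}=1$, and each circle peripheral to $z_i$ by $w_i$.

The result is a linear combination of laminations. It is an isotopy invariant of the *unframed* link, because the framing factor is $-A^3=1$ [Ka, Pr]. Fix $s\in\mathcal S$ and $k\ge1$, and let $\mathsf c(\cdot)$ be the coefficient of $s^k$. Write $K\cdot\lambda$ for a link $K$ placed above λ.

Let $\mathbf z=(z_i)$ vary near the centers of the disks $B_i$. A *cap* τ is a tangle above $\mathbb C\setminus\bigcup\bar B_i$ with two endpoints $x\ne y$ on the plane, taken up to isotopy. Moving $x$ and $y$ drags the cap along, so a function of τ is a multivalued function of $(x,y)$. The *short cap* is an unknotted arc just above the segment $[x,y]$.

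**Proposition 5.1.** There is a continuous function $\Psi(\tau;\mathbf z)$ with the following properties.

(i) It is holomorphic in $(x,y)$ and satisfies the Kauffman relations in τ.

(ii) If τ is the short cap together with a fixed link $K$ away from $y$, then $\Psi\to\sum_\lambda Z(\lambda)\,\mathsf c(K\cdot\lambda)$ as $x\to y$.

(iii) In the sense of distributions,
$$\Big(3\partial_x^2+\frac2{y-x}\partial_y+\sum_{i=1}^4\Big(\frac2{z_i-x}\partial_{z_i}-\frac{2\Delta_i}{(z_i-x)^2}\Big)\Big)\Psi=0 . \tag{5.1}$$

*Proof.* Let Ω be either the plane, or the half-plane $\Omega_H=\{\operatorname{Im}>-H\}$ with closed boundary. Take $x,y$ to be midpoints of edges of the hexagonal lattice.

Following [KS], let $\omega_{xy}$ be the symmetric difference of the percolation interfaces with a lattice path from $x$ to $y$. It consists of disjoint loops and one arc from $x$ to $y$. Its law does not depend on the path, because changing the path amounts to flipping finitely many hexagons. Erase the loops contained in the $B_i$, close the arc with τ, and set
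$$\Psi^\delta_\Omega(\tau;\mathbf z)=\mathbb E\Big[\mathsf c(\tau\cup\omega_{xy})\prod_iW_i\Big].$$

**Integrability.** Let $N$ be the maximal number of disjoint arcs of $\omega_{xy}$ of diameter at least $r$ in a large fixed disk, where $r$ is small and fixed. In disks avoiding $x$ and $y$, the configuration is ordinary percolation. So $N$ has all exponential moments by (I5).

Straighten the pieces of diameter less than $r$. This shows that $\omega_{xy}$ is isotopic in Σ, with $x,y$ fixed, to a configuration crossing the projection of τ at most $C(1+N)$ times. There are at most $N$ unerased peripheral loops. Hence $|\mathsf c|\le C^{1+N}$, locally uniformly in τ.

In the setting of (ii), the bound is also uniform as $x\to y$. Indeed, in minimal position each strand in $B(y,r)$ crosses $[x,y]$ at most once.

By Lemma 2.1(a), the integrand is therefore bounded in $L^{1+c}$ for some $c>0$. In particular, events of small probability contribute uniformly little.

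**Equicontinuity.** Follow the arc from $x$ until it leaves $B(x,r)$. The rest of this disk carries ordinary percolation, with monochromatic boundary conditions along the strand. By RSW, with probability $1-O(\varepsilon^c)$ no other strand joins $\partial B(x,r)$ to $B(x,\varepsilon)$. On this event, moving $x$ within $B(x,\varepsilon)$ does not change $\mathsf c$.

The argument holds up to ∂Ω, and it applies equally to $y$. Equicontinuity in $z_i$ follows from the arm bounds in (I5).

The integrands for $\Omega_H$ and $\mathbb C$ agree unless an interface travels from a fixed disk to distance $H$. Thus $|\Psi^\delta_{\Omega_H}-\Psi^\delta_{\mathbb C}|\le CH^{-c}$. Along a subsequence $\delta\to0$ we obtain locally uniform limits $\Psi_H$ (for $H\in\mathbb N$) and Ψ, and $\Psi_H\to\Psi$.

**Proof of (i).** The Kauffman relations hold configuration by configuration.

Let $v\notin\bigcup\bar B_i$ be a vertex, and let $x_0,x_1,x_2$ be the adjacent mid-edges in counterclockwise order. Couple the three configurations $\omega_{x_jy}$ by using a common path from $y$ to $v$. They have the same weights $W_i$. Let $\mathsf c_j$ be their three values of $\mathsf c$. Before the last half-edge is added, $v$ has degree 1 or 3.

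If the degree is 1, the three links are isotopic, so $\mathsf c_0=\mathsf c_1=\mathsf c_2$.

If the degree is 3, then in the $j$-th link strand $j$ rises to the cap and the other two strands are joined. Project the leg of the cap between strands 1 and 2. Link 0 then shows a crossing, and links 1 and 2 are its two smoothings. Hence $\mathsf c_0=A\mathsf c_1+A^{-1}\mathsf c_2$.

Since $-A=e^{2\pi i/3}$, in both cases $\mathsf c_0+e^{2\pi i/3}\mathsf c_1+e^{4\pi i/3}\mathsf c_2=0$. Therefore
$$\sum_j(x_j-v)\,\Psi^\delta_\Omega(x_j)=0 .$$
So discrete integrals along contractible contours vanish. By Morera's theorem the limits are holomorphic in $x$. The same argument applies to $y$.

**Proof of (ii).** Use a short path from $x$ to $y$. With probability $1-O(|x-y|^c)$, every interface meeting this path stays in $B(y,r)$. The arc and the short cap then form an unknot, and all nontrivial loops are unchanged. Now let $\delta\to0$ and apply Lemma 2.1(b).

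**Proof of (iii).** For $x,y\in\partial\Omega_H$, choose the path along the boundary. Then $\omega_{xy}$ is percolation with Dobrushin boundary conditions.

By (I1) and the optional stopping in Lemma 2.1(b), the boundary value of $\Psi_H$ is an expectation for SLE₆ and CLE₆. Its integrand is a topological quantity times $\prod\mathrm{CR}^{-2\Delta_i}$, computed for the outermost loops surrounding only $z_i$. It is therefore conformally covariant.

Let $g_t$ be the Loewner flow from $x$, stopped while the hull is small. By locality of SLE₆ its driving function is $x_t=x+\sqrt6B_t$. By the Markov property,
$$\prod_i|g_t'(z_i)|^{2\Delta_i}\,\Psi_H\big(x_t,g_t(y);g_t(\mathbf z)\big)$$
is a martingale. So $\Psi_H$ is annihilated by the generator, in the sense of distributions. The generator is the operator in (5.1) plus the mirror terms
$$\sum_i\Big(\frac2{z_i^*-x}\partial_{\bar z_i}-\frac{2\Delta_i}{(z_i^*-x)^2}\Big),\qquad z_i^*=\bar z_i-2\mathrm iH .$$

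Apply the generator to $\Psi_H$ for interior $x,y$, and integrate against a test function of $\mathbf z$. The result is holomorphic in $(x,y)$ and has zero distributional boundary values on a product of boundary intervals. It therefore vanishes identically. Every cap can be dragged to the boundary, so the equation holds for all caps.

As $H\to\infty$ the mirror terms tend to 0 as distributions. This proves (5.1). ∎

## 6. Removing loops: proof of Theorem 2

Suppose $\sum_n(x-y)^n\Psi_n(y,\mathbf z)$ solves (5.1). Then $n(3n-1)\Psi_n$ is a differential expression in $\Psi_0,\dots,\Psi_{n-1}$. Hence **a solution that is regular at $x=y$ is determined by its value there.** This remains true for distributions in $\mathbf z$.

For Möbius covariant functions, with the points at $0,z,1,\infty$, equation (5.1) becomes
$$\Big(\frac32\partial_x^2+\Big(\frac1x+\frac1{x-1}\Big)\partial_x+\frac{y(y-1)\,\partial_y}{x(x-1)(y-x)}+\frac{z(z-1)\,\partial_z}{x(x-1)(z-x)}-\mathcal V\Big)\Psi=0, \tag{6.1}$$
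where
$$\mathcal V=\frac{\Delta_1}{x^2}+\frac{\Delta_2}{(x-z)^2}+\frac{\Delta_3}{(x-1)^2}+\frac{\Delta_4-\Delta_1-\Delta_2-\Delta_3}{x(x-1)} .$$

**Lemma 6.1.** Let $G$ be bounded and holomorphic near $(y_0,z_0)$. Then (6.1) has a solution $\mathcal E[G]$ that is regular at $x=y$ and equals $G$ there. It continues along any given path of $x$ that starts at $y$ and then avoids $0,z,1,\infty,y$. Along this path $|\mathcal E[G]|\le C\sup|G|$, for $(y,z)$ in a smaller neighborhood independent of $G$.

*Proof.* Use $X=x/y$ as the variable and $(y,z/y)$ as parameters. The equation takes the form
$$(X-1)\partial_X^2\Psi+\big(\tfrac23+(X-1)\alpha\big)\partial_X\Psi=\mathcal A\Psi. \tag{6.2}$$
Here α is holomorphic, and $\mathcal A$ is a first-order operator in the parameters with holomorphic coefficients.

The Taylor recursion at $X=1$ divides by $n(n-\frac13)$. So the $n$-th coefficient is a sum over chains $0<n_1<\dots<n_l=n$. Apply Cauchy's estimate on $l$ nested polydisks. Each term is at most
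$$C^n\sup|G|\prod_{i\le l}\frac{n_i+l}{n_i^2}\le C^n\sup|G|\prod_{i\geq1}\Big(1+\frac l{i^2}\Big)\le C'^{\,n}\sup|G| .$$
There are at most $2^n$ chains, so the series converges near $X=1$.

Away from $X=1$, remove the $\partial_X$ term by an integrating factor and use Picard iteration. The $l$-th term involves $l$ parameter derivatives and $2l$ integrations. It is therefore at most $C\sup|G|\,(Cl)^l/(2l)!$, which is summable. ∎

Choose $y$ on a representative of $s$. For a function Ψ regular at $x=y$, continue it in $x$ once along $s$, until $x$ is close to $y$ again. Then put
$$\mathcal L\Psi=\frac1{6\pi i}\int\frac{\Psi\,dx}{x-y},$$
where $x$ makes three turns on a small circle around $y$.

**Lemma 6.2.** For the block in the channel $s$ and $\operatorname{Im}P$ large, $\mathcal L\,\mathcal E[F_\Delta]=wF_\Delta$.

*Proof.* Both sides continue analytically along any isotopy of $(z,y,s)$. So we may assume that $|z|\ll|y|\ll1$ and that $s$ is the circle $|x|=|y|$.

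Equation (6.2) involves the parameters $y$ and $z/y$ only through Euler derivatives and coefficients holomorphic at $y=z/y=0$. Conjugation by $z^{\Delta-\sigma}$ preserves this form. By the proof of Lemma 6.1, $z^{\sigma-\Delta}\mathcal E[F_\Delta]$ is a convergent power series in $y$ and $z/y$ along the whole path.

Its constant term $\mathsf u$, written in terms of $X=e^{2it}$, satisfies
$$\mathsf u''+\tfrac23\cot t\;\mathsf u'+\tfrac83\Delta\,\mathsf u=0,\qquad\mathsf u(0)=1. \tag{6.3}$$
So $\mathsf u={}_2F_1\big(\frac13+2\beta P,\frac13-2\beta P;\frac56;\sin^2\frac t2\big)$. Near $t=\pi$ we have $\mathsf u=\mathsf u_0+(\pi-t)^{1/3}\mathsf u_1$, with $\mathsf u_0,\mathsf u_1$ holomorphic. Gauss's formula gives
$$\mathsf u_0(\pi)=\frac{\Gamma(5/6)\Gamma(1/6)}{\Gamma(\frac12+2\beta P)\Gamma(\frac12-2\beta P)}=w .$$

The other coefficients come from the standard construction of [BPZ]. Define an operator $\mathcal O(x,y)$ from $V_\Delta$ to its completion by
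$$(e,\mathcal Oe)=\mathsf u,\qquad[L_n,\mathcal O]=(x^{n+1}\partial_x+y^{n+1}\partial_y)\mathcal O .$$
The vector $(\frac32L_{-1}^2-L_{-2})e$ is singular in $V_0$. Consequently the operator
$$\tfrac32\partial_x^2\mathcal O-\sum_{n\le-2}x^{-n-2}L_n\mathcal O-\sum_{n\ge-1}x^{-n-2}\mathcal OL_n-\frac{\partial_y\mathcal O}{x-y}$$
obeys the commutation relations of primary fields of weights 2 at $x$ and 0 at $y$. Its $(e,e)$ entry vanishes by (6.3), so it is zero.

By (3.1) and (3.2), this says that $\mathsf b_{34}(\mathcal O\chi(z))$ solves (6.1) as a formal series in $y$ and $z/y$.

The fields $x^{n+1}\partial_x+y^{n+1}\partial_y$ are tangent to the diagonal. Therefore $\mathcal O=\mathrm{Id}$ at $t=0$, and by uniqueness the formal series is the expansion of $\mathcal E[F_\Delta]$. For the same reason, the part of $\mathcal O$ generated by $\mathsf u_0$ equals $w\,\mathrm{Id}$ at $t=\pi$. The part generated by $(\pi-t)^{1/3}\mathsf u_1$ integrates to zero over three turns. ∎

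**Lemma 6.3.** Let $\gamma\ne s$ and $m,k\ge1$. The coefficient of $s^k$ in $s\cdot\gamma^m$ is $\binom m{m/2}$ if $k=1$ and $m$ is even. Otherwise it is 0.

*Proof.* Put $s$ and γ in minimal position, with $n>0$ intersections. Draw curves $\gamma_0,\dots,\gamma_m$ parallel to γ and interlacing its $m$ copies. Every smoothing of the diagram meets each $\gamma_j$ exactly $n$ times, and each of its components meets some $\gamma_j$.

A component isotopic to $s$ needs all these intersections. So it is the whole smoothing, and it forms no bigon with any $\gamma_j$. Opposite smoothings at consecutive crossings on one copy of γ would create such a bigon. Hence each copy is smoothed uniformly.

Suppose $m_+$ copies are smoothed one way and $m_-$ the other. The result is $s$, cut along γ and reglued with a shift of $m_+-m_-$ strands. By uniqueness of the Dehn–Thurston twist coordinate, it is isotopic to $s$ exactly when $m_+=m_-$. Its weight is then $A^{n(m_+-m_-)}=1$. ∎

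**Proof of Theorem 2.** Suppose that $Z(s^k)=\langle\phi_k\rangle_s$ for some $k\ge1$. Choose the disks $B_i$ disjoint from $s$, and take Ψ from Proposition 5.1 with the short cap.

This function is single-valued near $x=y$. By (ii) it is regular there, with value $Z(s^k)$. By uniqueness, it equals the integral $\langle\phi_k\rangle_s$ with $F_\Delta(q)$ replaced by $\mathcal E[F_\Delta]$. Lemma 6.1 lets us continue under the integral sign. Lemma 6.2 then gives
$$\mathcal L\Psi=\langle w\phi_k\rangle_s=\langle\phi_{k-1}\rangle_s .$$

We now compute $\mathcal L\Psi$ topologically. Dragging $x$ along $s$ produces a cap τ whose closure is $s$. Each turn of $x$ around $y$ inserts a full twist below τ.

Let $\mathsf e$ be the cup-cap tangle, so that $\mathsf e^2=\mathsf e$. Since $A+A^{-1}=1$, a half twist equals
$$A^{\pm1}+A^{\mp1}\mathsf e=\mathsf e+A^{\pm1}(1-\mathsf e).$$
As $A^2$ is a primitive cube root of unity, the average over three consecutive full turns inserts $\mathsf e$. The resulting cap is the short cap together with the closed curve $s$. By (i) and (ii),
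$$\langle\phi_{k-1}\rangle_s=\mathcal L\Psi=\sum_\lambda Z(\lambda)\,\mathsf c(s\cdot\lambda).$$

For $k\ge2$, Lemma 6.3 shows that the right side is $Z(s^{k-1})$. Starting from Proposition 4.2, we obtain (1.1) for all $k\ge1$. For $k=1$ we obtain
$$\langle\phi_0\rangle_s=Z(\varnothing)+\sum_{\gamma\ne s}\sum_{j\ge1}\binom{2j}jZ(\gamma^{2j}).$$
Add the terms with $\gamma=s$. On a high contour,
$$\sum_{j\ge0}\binom{2j}j\phi_{2j}=\frac{-2i\sin\theta}{\sqrt{w^2-4}}=1 .$$
This proves (1.2). ∎

**Proof of Corollary 3.** The left side of (1.2) does not depend on $s$. By Lemma 2.2 and Proposition 3.1, $\int\rho_0\,\mathcal G_P^s\,dP$ is entire in $P_1,\dots,P_4$. ∎

## 7. Proof of Theorem 1

Let all the $P_i$ be equal, and let them increase to $P_*$, so that $w_1\downarrow0$. Put $Z_2=\mathsf C(P_1,P_1,P_0)$, which is of order $w_1^{-2}$.

For a set $\mathcal T$ of laminations, let $Z(\mathcal T)=\sum_{\lambda\in\mathcal T}Z(\lambda)$. Let $E_{\mathcal T}$ be the lattice event that no interface is peripheral and that $\Lambda\in\mathcal T$.

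**Lemma 7.1.** Both limits below exist, the second uniformly in $\mathcal T$, and
$$\lim_{\delta\to0}\frac{\mathbb P^\delta[E_{\mathcal T}]}{4P_2^\delta(0,1)^2}=\lim_{P_1\uparrow P_*}\frac{Z(\mathcal T)}{Z_2^2}.$$

*Proof.* Take the $B_i$ of equal radius, centered at the sites $z_i$. Let $\pi_\delta$ be the probability that $z_i$ is joined to $\partial B_i$ in its own color. Write
$$\mathbb P^\delta[E_{\mathcal T}]=\pi_\delta^4\,\Theta^\delta,\qquad 2P_2^\delta(0,1)=\pi_\delta^2\,\Theta_2^\delta .$$
Then $\Theta^\delta$ and $\Theta^\delta_2$ are conditional probabilities given these arms. By RSW, $\Theta_2^\delta\ge c$.

For a lattice loop $\ell\subset B(z_i,\varepsilon)$ around $z_i$, let $H_i(\ell)$ be the event that ℓ is an interface whose outer layer of hexagons is joined to $\partial B_i$ in its own color. The event $\eta_i=\ell$ implies $H_i(\ell)$.

We use the standard one-arm coupling [GPS, Ca]. Given the color, the laws conditioned on $H_i(\ell)$ and on the arm from $z_i$ both dominate percolation in the annulus. Explore outward until the unconditioned configuration has a circuit of that color. This happens with probability $1-O(\varepsilon^c)$, and outside the circuit the two conditioned laws agree.

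Summing over the four loops gives
$$\mathbb E^\delta\Big[\mathbf 1_{\Lambda\in\mathcal T}\prod_i\mathrm{CR}(\eta_i,z_i)^{-2\Delta_1}\mathbf 1_{\eta_i\subset B(z_i,\varepsilon)}\Big]=K^4\big(\Theta^\delta+O(\varepsilon^c)\big),$$
where $K=\sum_\ell\mathbb P[H_1(\ell)]\,\mathrm{CR}(\ell,z_1)^{-2\Delta_1}$. The corresponding quantity for the points $0,1$, with an unweighted point at ∞, equals $K^2(\Theta_2^\delta+O(\varepsilon^c))$. As $\delta\to0$ the two expectations converge to truncated versions of $Z(\mathcal T)$ and $Z_2$.

It remains to remove the truncation. Suppose $\eta_i\not\subset B(z_i,\varepsilon)$. Then $\mathrm{CR}(\eta_i,z_i)$ is at least the distance $d_i$ from $z_i$ to the union of $\partial B(z_i,\varepsilon)$ and the interface arcs reaching it. By (I5), $\mathbb E[d_i^{-5/48}]<\infty$ and $\mathbb EW_j=O(1/w_1)$. By independence, the two truncation errors are $O_\varepsilon(w_1^{-3})$ and $O_\varepsilon(w_1^{-1})$.

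Thus every subsequential limit of $\Theta^\delta/(\Theta^\delta_2)^2$ lies within $C\varepsilon^c+C_\varepsilon w_1$ of $Z(\mathcal T)/Z_2^2$. Let $w_1\to0$ and then $\varepsilon\to0$. ∎

We next compute $\rho_*=\lim\rho/Z_2^2$. It is proportional to (1.3) at $P_i=P_*$. The definition of ρ gives $\rho_*(P_0)=\sqrt{2/3}$.

The zeros of $\Upsilon(\frac Q2+xP_0)$ are $x=\pm(5+4m+6n)$ with $m,n\ge0$. So the orders of the even function $\rho_*$ at $p=1,2,\dots$ have generating function
$$\frac{2t^2(1+t^3)^2}{(1-t^4)(1-t^6)}-\frac{t^2+t^3}{(1-t^2)(1-t^3)}=\frac{t-t^3}{1-t^4}-\frac{t-t^2}{1-t^3}.$$
This is exactly the divisor of $\mathsf r(p)$. Hence $16^{2\Delta}\rho_*/\mathsf r$ is a constant times the exponential of a real even polynomial. Along the imaginary axis, Stirling's formula bounds it above and below by powers of $|p|$. So it is constant.

Since $\mathsf r(1)=3\Gamma(2/3)/(4\Gamma(1/3))$ and $dP=dp/\sqrt{24}$, dominated convergence gives
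$$2\langle\phi\rangle_\gamma/Z_2^2\longrightarrow[\phi]_\gamma .$$

Two sites lie in the same cluster exactly when no interface separates them. By color symmetry,
$$P^\delta_{1234}=\tfrac12\mathbb P^\delta[E_{\{\varnothing\}}],\qquad P^\delta_{12|34}=\tfrac12\mathbb P^\delta[E_{\mathcal T}],$$
where $\mathcal T$ consists of the $\gamma^{2j}$ with $j\ge1$ and γ separating $\{z_1,z_2\}$ from $\{z_3,z_4\}$.

By Lemma 2.1(c), $\sum_\lambda3^{|\lambda|}Z(\lambda)/Z_2^2$ stays bounded. We may therefore pass to the limit termwise in (1.1) and (1.2). Finally,
$$\sum_{j\ge1}\binom{2j}j\phi_{2j}=1-\phi_0=\frac{e^{i\theta}}{\cos\theta},\qquad \sum_{j\ge1}\phi_{2j}=\frac{\sin^2\theta}{i\cos\theta\,\sin3\theta}.$$
Together with Lemma 7.1, this proves Theorem 1. ∎
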